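# Partial data inverse problems for general quasilinear conductivities on smooth manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a conductivity $\gamma(x,u,\nabla u)$, analytic in the gradient, is determined by Dirichlet-to-Neumann data on any open piece of the boundary. The result holds on every smooth compact Riemannian manifold of dimension $n\ge2$. The conductivity may depend on the full gradient, and its linear part is an unknown smooth function. The same method solves the linearized local Calderón problem for the Schrödinger equation in an arbitrary smooth background.

## 1. Introduction and statement of results

Let $(M,g)$ be a compact connected smooth Riemannian manifold of dimension $n\ge2$ with nonempty smooth boundary, for instance the closure of a smooth bounded domain in $\mathbb R^n$. Let $\mathbb K$ be $\mathbb R$ or $\mathbb C$, fix $\lambda\in\mathbb K$, and consider the problem
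$$
\operatorname{div}(\gamma(x,u,du)\nabla u)=0\ \text{ in }M,\qquad u=\lambda+f\ \text{ on }\partial M. \tag{1.1}
$$
The $\mathbb K$-valued function $\gamma(x,\tau,p)$ is defined for $\tau\in\mathbb K$ and $p\in T_x^*M\otimes\mathbb K$. We make two assumptions.

(i) In local coordinates, the map $(\tau,p)\mapsto\gamma(\cdot,\tau,p)\in C^{1,\alpha}$ is $C^\infty$ if $\mathbb K=\mathbb R$, and holomorphic if $\mathbb K=\mathbb C$. Here $0<\alpha<1$.

(ii) The function $\gamma(\cdot,\lambda,0)$ is in $C^\infty(M)$ and has positive real part.

For $f$ small in $C^{2,\alpha}(\partial M)$, problem (1.1) has a unique solution close to $\lambda$; see Appendix A. Given a nonempty open set $\Gamma\subset\partial M$, put
$$
\Lambda^\Gamma_\gamma(\lambda+f)=\gamma(x,u,du)\,\partial_\nu u|_\Gamma,\qquad f\in C_0^\infty(\Gamma)\text{ small}.
$$

**Theorem 1.1.** *Let $\gamma_1,\gamma_2$ satisfy (i) and (ii), and suppose that $\Lambda^\Gamma_{\gamma_1}(\lambda+f)=\Lambda^\Gamma_{\gamma_2}(\lambda+f)$ for all small $f\in C_0^\infty(\Gamma)$. Then*
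$$
\partial_\tau^k\partial_p^\beta\gamma_1(x,\lambda,0)=\partial_\tau^k\partial_p^\beta\gamma_2(x,\lambda,0)\qquad\text{for all }x\in M\text{ and all }k,\beta.
$$
*In particular, $\gamma_1=\gamma_2$ identically if $\mathbb K=\mathbb C$. The same is true if $\mathbb K=\mathbb R$, the $\gamma_j$ are real analytic in $p$, and the hypotheses hold for every $\lambda\in\mathbb R$.*

**Remark 1.2.** Kian, Krupchyk and Uhlmann [KKU] treated Euclidean domains and conductivities $\gamma(x,u,\omega\cdot\nabla u)$, with a fixed direction $\omega$ and $\gamma(x,\tau,0)=1$. They used a set of constants $\lambda$ with a limit point. Theorem 1.1 contains this result and their semilinear one. It removes the fixed direction, the normalization and the flatness, and it needs only one constant $\lambda$.

**Remark 1.3.** Dependence on the full gradient was previously handled with full Euclidean data, in [CFKKU] for $n\ge3$ and in [LW] for $n=2$. For partial data, Wu and Zhou [WZ] treat planar domains, assuming that $\gamma_j(x,\tau,0)=1$ and that $\gamma_1,\gamma_2$ agree to infinite order on the boundary. For linear conductivities, uniqueness from an arbitrary $\Gamma$ is proved in [IUY] for $n=2$ and in the preprint [OAI] for $n\ge3$.

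**Remark 1.4.** Analyticity is used only to pass from the Taylor series to $\gamma$. Some such hypothesis is needed for the global conclusion, since small data do not detect a change of $\gamma$ on $\{|p|\ge1\}$. We do not decide whether a merely smooth $\gamma$ is determined in a full neighborhood of $p=0$.

The linear part of $\gamma$ will be recovered from the following density result.

**Theorem 1.5.** *Let $q_1,q_2\in C^\infty(M;\mathbb C)$, and assume that $0$ is not a Dirichlet eigenvalue of $L_j=\Delta_g+q_j$, $j=1,2$. Let $f\in L^\infty(M)$ satisfy*
$$
\int_M fu_1u_2\,dV=0 \tag{1.2}
$$
*for all $u_j\in C^\infty(M)$ with $L_ju_j=0$ and $\operatorname{supp}(u_j|_{\partial M})\subset\Gamma$. Then $f=0$. Equivalently, the products $u_1u_2$ span a dense subspace of $L^1(M)$.*

For $q_1=q_2$ this is the injectivity of the linearized local Dirichlet-to-Neumann map. It was proved for the Euclidean Laplacian in [DKSU], and for real analytic backgrounds by Busch, Liimatainen and Uhlmann [BLU]. The latter authors observe that the method of [OAI] does not appear to give such a density theorem. For the nonlinear problem of recovering a potential on a fixed manifold, see also [CJLT].

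We now describe the proofs. Higher order linearization [FO, LLLS] leads to equations $L_1w=Pu$, where $P$ is a differential operator, $L_2u=0$, and $w$ has zero Cauchy data on $\Gamma$. We show that, locally, $u\mapsto w$ is itself a differential operator. To do so we continue its kernel up to the diagonal and prove that the kernel grows at most polynomially there. The leading coefficient of this operator is a conformal Killing tensor which vanishes on an open set, and this forces the operator to be zero.

Part of this framework appears in [OAI]: the continuation of a two-point kernel from a cross by common bases (see also [Z]), the use of its flux through small spheres, and the duality argument for jets, which goes back to Malgrange. We apply it to an inhomogeneous system and organize the continuation by distance functions of negatively curved conformal metrics. In place of the spherical harmonic estimate of [OAI], we use a Rellich–Morawetz identity for $\Delta_x-\Delta_y$. No result of [OAI] is assumed.

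Section 2 contains the local result and the proof of Theorem 1.5. Theorem 1.1 is deduced in Section 3, and Appendix A treats the forward problem.

## 2. Proof of Theorem 1.5

### 2.1. Local result

Push $\partial M$ outwards by a small smooth bump over an open disc $\Gamma_0$ with $\overline{\Gamma_0}\subset\Gamma$, and extend $g,q_1,q_2$ smoothly. This gives a compact manifold $\widetilde M$ with interior $X=M^{\rm int}\cup\Gamma_0\cup E_0$, where $E_0$ is the connected open set that was added.

If the bump is small, $L_j$ has a Dirichlet inverse $G_j$ on $\widetilde M$, with symmetric kernel $G_j(x,y)$. Fix a ball $O\Subset E_0$ and set
$$
\mathcal H_j=\{G_ja:\ a\in C_0^\infty(O)\}.
$$
Elements of $\mathcal H_j$ solve $L_ju=0$ in $M$, and their traces on $\partial M$ are supported in $\Gamma$.

Let $E$ be a connected open set with $E_0\subset E\subset X$, and put $K=X\setminus E$. Call $x_0\in K$ *accessible* if it lies on the boundary of a coordinate ball contained in $E$. Since $X$ is connected, such points exist whenever $E\ne X$.

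**Proposition 2.1.** *Every accessible point $x_0$ has a connected neighborhood $V\subset X\setminus\overline O$ with the following property. Let $P$ be a differential operator whose coefficients are in $L^\infty(\widetilde M)$ and vanish on $E$. Suppose that $Tu:=G_1Pu$ vanishes on $O$ for all $u\in\mathcal H_2$. Then there is $N$ such that, for $x\in V$ and $u\in\mathcal H_2$, the value $Tu(x)$ depends only on the $N$-jet of $u$ at $x$.*

The proof occupies Sections 2.2–2.5. Note that $Tu=0$ on $E$, by unique continuation.

Put $R(x,y)=P_xG_2(x,y)$. On open subsets of $X\times X$ away from the diagonal, consider the system
$$
L_{1,x}W=R,\qquad L_{2,y}W=0. \tag{2.1}
$$
Locally $|R|\le C\operatorname{dist}(x,y)^{-N_0}$ for some $N_0$. The operator $L_{1,x}+L_{2,y}$ is elliptic, so solutions of (2.1) are in $C^1\cap H^2_{\rm loc}$. The difference of two solutions satisfies unique continuation, both jointly and in each variable.

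For $y\in E$, the function $G_1(R(\cdot,y))(x)$ solves (2.1). By hypothesis it vanishes on $E\times O$, and hence on $E\times E$. Thus
$$
W(x,y)=\begin{cases}G_1(R(\cdot,y))(x),&y\in E,\\ 0,&x\in E,\end{cases} \tag{2.2}
$$
is a well defined solution of (2.1) on $\{x\ne y:\ x\in E\text{ or }y\in E\}$.

### 2.2. Some facts about continuation from a cross

Write $\|\cdot\|_A$ for the $L^2(A)$ norm. We shall use inequalities of the form
$$
\|u\|_{A_1}\le C\|u\|_{A_0}^{\theta}\|u\|_A^{1-\theta}\qquad\text{when }L_ju=0\text{ in }A. \tag{2.3}
$$
If $A$ is connected, $A_1\Subset A$, and $A_0\subset A$ is open and nonempty, a chain of three-ball inequalities gives (2.3) with some $\theta>0$. We also need explicit exponents.

Let $\varphi$ be real and smooth, with $d\varphi\neq0$ on the compact set $\overline A$. Assume that, for some metric conformal to $g$,
$$
\operatorname{Hess}\varphi(\nabla\varphi,\nabla\varphi)+\operatorname{Hess}\varphi(\xi,\xi)>0\quad\text{on }\overline A,\text{ when }\xi\perp\nabla\varphi,\ |\xi|=|\nabla\varphi|. \tag{2.4}
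$$
Hörmander's Carleman estimate [H, Chapter VIII] then gives $\|e^{\varphi/h}v\|\le C\|e^{\varphi/h}L_jv\|$ for $v\in C_0^\infty(A)$ and small $h>0$.

**Lemma 2.2.** *Let $\varphi$ be as above, let $A_0,A_1\subset A$ be open, and let $\beta_+>0$ and $\beta_->\beta_0>0$. Suppose that $\chi\in C_0^\infty(A)$, that $\chi=1$ and $\varphi>-\beta_0$ on $A_1$, and that*
$$
\operatorname{supp}d\chi\subset\{\varphi<-\beta_-\}\cup\big(A_0\cap\{\varphi<\beta_+\}\big).
$$
*Then (2.3) holds with $\theta=(\beta_--\beta_0)/(\beta_++\beta_-)$.*

*Proof.* The Carleman estimate for $\chi u$ and interior regularity give
$$
\|u\|_{A_1}\le Ce^{(\beta_++\beta_0)/h}\|u\|_{A_0}+Ce^{-(\beta_--\beta_0)/h}\|u\|_A.
$$
Now optimize in $h$. ∎

**Lemma 2.3.** *Let $A,A'\Subset X$ be connected open sets with disjoint closures. Let $A_0\Subset A$ and $A_0'\Subset A'$ be open and nonempty. Suppose that (2.3) holds for $L_1$ and $(A,A_0,A_1)$ with exponent $\theta$, and for $L_2$ and $(A',A_0',A_1')$ with exponent $\theta'$, where $\theta+\theta'>1$.*

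*If $W$ solves (2.1) near $(\overline A\times\overline{A_0'})\cup(\overline{A_0}\times\overline{A'})$, then there is a solution on $A_1\times A_1'$ which equals $W$ on $(A_1\cap A_0)\times A_1'$.*

*Proof.* Subtracting $G_1(1_AR(\cdot,y))(x)$, we may assume that $R=0$.

Restriction from $\{u\in L^2(A):L_1u=0\}$ to $L^2(A_0)$ is compact and injective. So the first space has an orthonormal basis $(e_k)$ which is orthogonal in $L^2(A_0)$. The singular values $s_k=\|e_k\|_{A_0}$ decay faster than any power of $k$, because the restriction factors through every Sobolev space on an intermediate smooth domain.

Set $w_k(y)=s_k^{-2}(W(\cdot,y),e_k)_{L^2(A_0)}$ for $y\in A'$. Then $L_2w_k=0$ and $\|w_k\|_{A'}\le Cs_k^{-1}$. For $y\in A_0'$ we also have $w_k(y)=(W(\cdot,y),e_k)_{L^2(A)}$, so $\|w_k\|_{A_0'}\le C$. Therefore
$$
\|e_k\|_{A_1}\|w_k\|_{A_1'}\le Cs_k^{\theta+\theta'-1},
$$
and $\sum e_k(x)w_k(y)$ converges in $L^2(A_1\times A_1')$ to a solution.

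The series also converges in $L^2(A_0\times A')$, as an orthogonal expansion in $x$. Its sum there is $W$ for $y\in A_0'$, and hence for all $y\in A'$ by unique continuation. ∎

### 2.3. Negatively curved conformal metrics

Let $x_0$ be accessible. After shrinking the ball in $E$, we find a function $\phi_0$ near $x_0$ with $\phi_0(x_0)=0$, $d\phi_0(x_0)\ne0$, and $\phi_0<0$ on $K\setminus\{x_0\}$. For $g_0=e^{2a\phi_0}g$ we have
$$
\operatorname{Hess}_{g_0}\phi_0=\operatorname{Hess}_g\phi_0-2a\,d\phi_0^2+a|d\phi_0|_g^2\,g,
$$
which is positive on $\ker d\phi_0$ when $a$ is large. Hence $\phi=e^{b\phi_0}-1$ is strictly $g_0$-convex near $x_0$ when $b$ is large.

Let $d(x,y)$ be the $g_0$-distance, $|x|=d(x,x_0)$, and $B_k=\{|x|<kr\}$. Take $r$ so small that the properties above hold on $\overline{B_8}\subset X\setminus\overline O$, that $d\phi\neq0$ there, and that the balls are $g_0$-convex.

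For a smooth convex nondecreasing function $\Phi$, define on $B_8$
$$
g_\Phi=e^{2\psi}g,\qquad \psi=a\phi_0+\psi_0,\qquad \psi_0=-\log(64r^2-|x|^2)+\Phi(\phi).
$$
This metric is complete. The sectional curvature of a plane $\Pi$ is
$$
\sec\Pi=e^{-2\psi_0}\big(\sec_{g_0}\Pi-\operatorname{tr}_\Pi\operatorname{Hess}_{g_0}\psi_0-|\nabla\psi_0|_{\Pi^\perp}^2\big)\le-ce^{-2\psi}(1+\Phi'(\phi)), \tag{2.5}
$$
where the middle expression is computed in $g_0$. The inequality holds for small $r$, since the logarithmic term has Hessian at least $(64r^2)^{-1}g_0$.

So $(B_8,g_\Phi)$ is a Cartan–Hadamard manifold. Its distance function $\rho(x,y)$ is smooth off the diagonal, and $|\nabla_x\rho|=|\nabla_y\rho|=1$.

Identify vectors at $x$ and $y$ by parallel transport along the connecting geodesic. Denote by $\parallel$ and $\perp$ their components relative to it. If $\sec\le-\kappa<0$ along this geodesic and $\kappa\rho^2\le1$, then
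$$
\operatorname{Hess}\rho\big((\xi,\eta),(\bar\xi,\bar\eta)\big)\ge c\big(\rho^{-1}|\xi^\perp-\eta^\perp|^2+\kappa\rho(|\xi^\perp|^2+|\eta^\perp|^2)\big). \tag{2.6}
$$
Indeed, by the second variation formula the left side is at least $\int_0^\rho(|J'|^2+\kappa|J|^2)$, where $J$ is the normal Jacobi field with end values $\xi^\perp,\eta^\perp$. One then uses
$$
|\xi^\perp-\eta^\perp|^2\le\rho\int|J'|^2,\qquad \rho\sup|J|^2\le2\int|J|^2+2\rho^2\int|J'|^2.
$$

**Lemma 2.4.** *Let $z\in B_8\times B_8$ with $\rho(z)=D>0$. A solution of (2.1) defined on $\{\rho>D\}$ near $z$ extends as a solution to a neighborhood of $z$.*

*Proof.* Use $g_\Phi$-normal coordinates at the two components of $z$, with first axes along $\nabla_x\rho$ and $\nabla_y\rho$. By (2.6) and Taylor's formula, there are $c,r_1>0$ such that
$$
\rho(x,y)-D\ge f(x)+f(y),\qquad f(x)=x_1+5c|x'|^2-c|x|^2,
$$
for $|x|,|y|\le r_1$. In this proof $|\cdot|$ is the norm in the new coordinates.

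For small $r_1$ we have $|f|\le2|x|$, and $\varphi=f-c|x|^2$ satisfies (2.4). For small $\varepsilon>0$, take in both variables
$$
\begin{aligned}
A&=\{|x|<r_1,\ f>-\varepsilon\},\\
A_0&=\{|x|<r_1/2,\ f>\varepsilon+\varepsilon^3\},\\
A_1&=\{|x|<r_1/4,\ \varphi>-\varepsilon^3,\ f<\varepsilon+2\varepsilon^3\}.
\end{aligned}
$$
The set $A$ is connected, and $\rho>D$ on the closed cross in Lemma 2.3.

Let $\chi=\chi_0(x)\chi_1(f)$. Here $\chi_0$ equals $1$ for $|x|\le r_1/4$ and is supported in $|x|<r_1/2$. The function $\chi_1$ equals $1$ on $[-\varepsilon+\varepsilon^3,\varepsilon+2\varepsilon^3]$ and is supported in $(-\varepsilon,\varepsilon+3\varepsilon^3)$.

We have $\varphi\le f-cf^2/4$, and $\varphi<-2\varepsilon$ on $\operatorname{supp}\chi\cap\{|x|\ge r_1/4\}$. So Lemma 2.2 applies with
$$
\beta_+=\varepsilon,\qquad\beta_-=\varepsilon+c\varepsilon^2/8,\qquad\beta_0=\varepsilon^3,
$$
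and gives $\theta>1/2$. Lemma 2.3 yields a solution on $A_1\times A_1$.

This solution agrees with the given one near some point $(s_1e_1,0)$ with $s_1e_1\in A_1\cap A_0$. Unique continuation along the segment $(se_1,0)$, $0<s\le s_1$, shows that the two agree on $\{\rho>D\}$ near $z$. ∎

### 2.4. Continuation up to the diagonal

Put $K_\delta=\{x\in K\cap\overline{B_8}:\phi(x)\ge-\delta\}$. These compact sets shrink to $\{x_0\}$ as $\delta\to0$.

**Lemma 2.5.** *There is $\delta_*>0$, independent of $P$, with $K_{\delta_*}\subset B_1$, such that (2.1) has a solution $W$ on*
$$
\{(x,y)\in B_5\times B_5:\ x\ne y,\ \phi(x)>-\delta_*\}
$$
*which vanishes for $x\in E$.*

*Proof.* **Step 1: separated points.** Let $S=B_6\setminus\overline{B_3}$. This set is connected and meets $E$, since $\phi>0$ on the geodesic ray from $x_0$ in the direction $\nabla\phi$. Take $A'=B_7\setminus\overline{B_2}$, $A_1'=S$, and a ball $A_0'\Subset S\cap E$. Then (2.3) holds with some $\theta'>0$.

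Next let $A=B_1$ and $\varphi=\phi-c|x|^2$, with $c$ so small that $\varphi$ is strictly convex and has no critical point in $\overline A$. For small $\varepsilon$, put $A_0=B_{3/4}\cap\{\phi>\varepsilon\}\Subset E$. Let $A_1$ be the component containing $x_0$ of
$$
B_{1/2}\cap\{\varphi>-\varepsilon,\ \phi<2\varepsilon\}.
$$
It meets $A_0$ along the same ray. Use a cutoff equal to $1$ on $B_{1/2}\cap\{\phi\le2\varepsilon\}$ and supported in $B_{3/4}\cap\{\phi\le3\varepsilon\}$. Lemma 2.2 applies with $\beta_+=4\varepsilon$, $\beta_-=cr^2/8$ and $\beta_0=\varepsilon$, so $\theta\to1$ as $\varepsilon\to0$.

For small $\varepsilon$, Lemma 2.3 therefore gives a solution on $A_1\times S$. By unique continuation, first in $x$ and then in $y$, it agrees with (2.2) wherever both are defined. The same argument works on $S\times A_1$. We keep the notation $W$ for the extended function.

Choose $\delta_*$ so that $K_{\delta_*}\subset A_1$, and write $\mathcal Q=\overline{B_4}\times\overline{B_4}$. Then $W$ is defined near every off-diagonal pair satisfying
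$$
(x,y)\in(\overline{B_5}\times\overline{B_5})\setminus\mathcal Q^{\rm int},\qquad\max(\phi(x),\phi(y))>-\delta_*. \tag{2.7}
$$

**Step 2: sliding.** Let $\Phi_1$ be smooth and convex, zero on $(-\infty,-\delta_*]$ and positive elsewhere. Let $\rho_\mu$ be the distance of $g_{\mu\Phi_1}$, $\mu\ge0$. It is nondecreasing and continuous in $\mu$.

Choose $D$ larger than the length, in the metric with $\mu=0$, of every $g_0$-geodesic segment in $\overline{B_5}$. Put
$$
\mathcal D_\mu=\{(x,y)\in B_5\times B_5:\ \rho_\mu(x,y)>D\}.
$$
Then $\mathcal D_0=\emptyset$. By the convexity of $\phi$, the inequality $\rho_\mu(x,y)\ge D$ implies $\max(\phi(x),\phi(y))>-\delta_*$. So $W$ is defined on $\mathcal D_\mu\setminus\mathcal Q$, by (2.7).

Call $\mu$ *good* if $W|_{\mathcal D_\mu\setminus\mathcal Q}$ extends to a solution $W_\mu$ on $\mathcal D_\mu$. Prolonging the geodesic from $x$ through $y$ shows that every component of $\mathcal D_\mu$ leaves $\mathcal Q$, so $W_\mu$ is unique. Since $\mathcal D_\mu=\bigcup_{\mu'<\mu}\mathcal D_{\mu'}$, the good values form a closed interval containing $0$.

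Let $\mu$ be good, and let $z\in\mathcal Q$ satisfy $\rho_\mu(z)=D$. We find a Euclidean ball $U_z$ centered at $z$, in fixed coordinates on $B_8\times B_8$, and a solution on $U_z$ which equals $W_\mu$ on $U_z\cap\mathcal D_\mu$.

- If $z\in\mathcal Q^{\rm int}$, use Lemma 2.4 and take $U_z\subset\mathcal Q^{\rm int}$.
- If $z=(x,y)\in\partial\mathcal Q$, say with $y\in\partial B_4$, use $W$ itself. Move $x$ slightly away from $y$, and then move $y$ outwards by much less. This shows that the connected set $U_z\cap\mathcal D_\mu$ leaves $\mathcal Q$. Hence $W=W_\mu$ on that set.

If the concentric balls $\frac13U_z$ and $\frac13U_{z'}$ meet, then the convex set $U_z\cap U_{z'}$ contains $z$ or $z'$. It therefore meets $\mathcal D_\mu$, and the two local solutions agree on it. So these solutions glue with $W_\mu$ on $\mathcal D_\mu\cup\bigcup_z\frac13U_z$, consistently with $W$ outside $\mathcal Q$.

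By compactness, this union contains $\mathcal D_{\mu'}\cap\mathcal Q$ for $\mu'>\mu$ close to $\mu$. Thus every $\mu$ is good.

Finally, $\rho_\mu(x,y)\to\infty$ when $x\ne y$ and $\phi(x)>-\delta_*$. This gives a solution on the stated set. For $x\in E$ it vanishes when $y\notin\overline{B_4}$, and hence for all $y$ in the connected set $B_5\setminus\{x\}$. ∎

### 2.5. Growth near the diagonal

For $0<\delta\le\delta_*/2$, set
$$
\mathcal M(\delta,\varrho)=1+\sup\{|W|+|dW|:\ x\in K_\delta,\ \varrho\le d(x,y)\le r\}.
$$

**Lemma 2.6.** *There is $C$ such that, for all large $\mu$ and all $0<\delta\le\delta'\le\delta_*/2$,*
$$
\mathcal M\big(\delta,e^{-\mu(\delta'-\delta)}\big)\le e^{C\mu}\,\mathcal M(\delta',\mu^{-2}). \tag{2.8}
$$

*Proof.* Take $\Phi(\phi)=\mu(\phi+\delta')$. Gradients, Laplacians and volumes refer to $g_\Phi$, and constants are independent of $\mu,\delta,\delta'$.

Consider pairs with $x\in B_1$ and $d(x,y)\le3\mu^{-2}$. On the $g_0$-ball of radius $10\mu^{-2}$ about $x$, the function $\psi$ varies by $O(\mu^{-1})$. Hence the connecting $g_\Phi$-geodesic stays in this ball, and
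$$
\rho\asymp e^{\mu(\phi(x)+\delta')}d(x,y).
$$
By (2.5), along this geodesic we have
$$
-C\mu\kappa\le\sec\le-\kappa,\qquad\text{where }\kappa=\kappa(x)=c\mu e^{-2\psi(x)}\text{ and }\kappa\rho^2\le C\mu^{-3}. \tag{2.9}
$$
By Laplacian comparison, both $\Delta_x\rho$ and $\Delta_y\rho$ lie between $(n-1)/\rho$ and $(n-1)/\rho+C\mu\kappa\rho$. In particular,
$$
|\Delta_x\rho-\Delta_y\rho|\le C\mu\kappa\rho,\qquad0\le\Delta_y\rho\le n/\rho. \tag{2.10}
$$

Let $\chi=1$ on $[0,2]$ and $\chi=0$ on $[3,\infty)$. For $x\in B_1$ with $\phi(x)>-\delta_*$, put
$$
v=\chi(\mu^2d(x,y))\,e^{-\frac{n-2}2(\psi(x)+\psi(y))}\,W.
$$
Let $\varepsilon=C_1\mu^{-2}$ with $C_1$ large. Then $\rho\ge\varepsilon$ and $d\le3\mu^{-2}$ force $\phi(x)>-\delta'$. Since $W=0$ for $x\notin K$, the set $\operatorname{supp}v\cap\{\rho\ge\varepsilon\}$ is compact and contained in
$$
\{x\in K_{\delta'},\ e^{-C\mu}\le d(x,y)\le3\mu^{-2}\}.
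$$
All integrals below are over $\{\rho\ge\varepsilon\}$, and no boundary terms arise.

We have
$$
\Delta_{g_\Phi}\big(e^{-\frac{n-2}2\psi}u\big)=e^{-\frac{n+2}2\psi}\Big(\Delta_g-\tfrac{n-2}2\Delta_g\psi-\tfrac{(n-2)^2}4|d\psi|_g^2\Big)u.
$$
Hence $F_1=\Delta_xv$ and $F_2=\Delta_yv$ satisfy
$$
|F_j|\le C\mu\kappa|v|+e^{C\mu}\mathcal M',\qquad\mathcal M':=\mathcal M(\delta',\mu^{-2}). \tag{2.11}
$$
The last term accounts for $R$ and for the derivatives of the cutoff.

For a metric of any signature, with gradient $\mathrm D$ and Laplacian $\Box$, integration by parts gives
$$
\int\operatorname{Hess}\Theta(\mathrm Dv,\mathrm D\bar v)=\frac12\int\Box\Theta\,\langle\mathrm Dv,\mathrm D\bar v\rangle-\operatorname{Re}\int\Box v\,\langle\mathrm D\Theta,\mathrm D\bar v\rangle. \tag{2.12}
$$
This holds for real $\Theta\in C^2$ and $v\in H^2_{\rm loc}$ whose supports have compact intersection. We set
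$$
\Theta=(\rho-\varepsilon)_+^{2n},\qquad\omega=\rho\Theta',\qquad\xi=\nabla_xv,\qquad\eta=-\nabla_yv,
$$
where primes denote $\rho$-derivatives, and
$$
I=\iint\omega\kappa(|\xi|^2+|\eta|^2),\qquad J=\iint\omega(|F_1|^2+|F_2|^2).
$$

*First identity.* Apply (2.12) to the metric $g_\Phi\oplus(-g_\Phi)$. Then $\Box=\Delta_x-\Delta_y$ and $\mathrm Dv=(\xi,\eta)$. The level sets of $\rho$ are characteristic, because $|\nabla_x\rho|=|\nabla_y\rho|$. Thus
$$
\Box\Theta=\Theta'(\Delta_x\rho-\Delta_y\rho),\qquad|\langle\mathrm D\Theta,\mathrm Dv\rangle|=\Theta'|\xi^\parallel-\eta^\parallel|.
$$
Since $\rho\Theta''\ge\Theta'$, inequality (2.6) gives
$$
\operatorname{Hess}\Theta(\mathrm Dv,\mathrm D\bar v)\ge c\,\omega\big(\rho^{-2}|\xi-\eta|^2+\kappa|\eta^\perp|^2\big).
$$
By (2.10), the right side of (2.12) is at most
$$
C\iint\omega\,\rho^{-1}|\xi-\eta|\,\big(\mu\kappa\rho(|\xi|+|\eta|)+|F_1|+|F_2|\big).
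$$
Using the Cauchy–Schwarz inequality and $\mu^2\kappa\rho^2\le C/\mu$, we get
$$
\iint\omega\big(\rho^{-2}|\xi-\eta|^2+\kappa|\eta^\perp|^2\big)\le C(J+I/\mu). \tag{2.13}
$$

*Second identity.* Fix $x$ and apply (2.12) in $y$, with the function $\Theta_1(\rho)$ that vanishes for $\rho\le\varepsilon$ and satisfies $\Theta_1''=\omega$. We have $0\le\Theta_1'\le\rho\Theta\le\rho\omega/(2n)$. The convexity of $\rho$ and (2.10) give
$$
\int\omega|\eta^\parallel|^2dy\le\frac34\int\omega|\eta|^2dy+\int\omega\rho|F_2||\eta|\,dy.
$$
Therefore
$$
\int\omega|\eta|^2dy\le C\int\omega\big(|\eta^\perp|^2+\rho^2|F_2|^2\big)dy. \tag{2.14}
$$
Also $\Delta_y\Theta\ge\Theta'/\rho$, so $\int\Theta'\rho^{-1}|v|^2dy\le2\int\Theta'|v||\eta|\,dy$. This yields
$$
\int\omega\rho^{-2}|v|^2dy\le4\int\omega|\eta|^2dy. \tag{2.15}
$$

*Conclusion.* Multiply (2.14) and (2.15) by $\kappa(x)$ and integrate in $x$. From (2.13), (2.14) and $\kappa\rho^2\le1$ we obtain $I\le C(J+I/\mu)$. From (2.9), (2.11) and (2.15) we obtain $J\le CI/\mu+e^{C\mu}\mathcal M'^2$. Both integrals are finite, so for large $\mu$
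$$
\iint\omega\kappa\rho^{-2}|v|^2\le4I\le e^{C\mu}\mathcal M'^2.
$$
Thus the $L^2$ norm of $W$ over $\{\rho\ge2\varepsilon,\ d\le2\mu^{-2}\}$ is at most $e^{C\mu}\mathcal M'$.

Let $x\in K_\delta$ and $e^{-\mu(\delta'-\delta)}\le d(x,y)\le\mu^{-2}$. On the ball of radius $d(x,y)/10$ about $(x,y)$ we have $\rho\ge c\ge2\varepsilon$, so this ball lies in the region just considered. Interior estimates for $(L_{1,x}+L_{2,y})W=R$ now give $|W|+|dW|\le e^{C\mu}\mathcal M'$ at $(x,y)$. For $d(x,y)\ge\mu^{-2}$ the bound is trivial. ∎

*Proof of Proposition 2.1.* Let $\mu_j=2^j\mu_0$, $\delta_0=\delta_*/2$, and $\delta_{j+1}=\delta_j-\mu_j^{-1/2}$. For large $\mu_0$ we have $\delta_j\ge3\delta_*/8$ and $e^{-\sqrt{\mu_j}}\le\mu_{j+1}^{-2}$ for all $j$. Then (2.8) gives
$$
\mathcal M(\delta_{j+1},\mu_{j+1}^{-2})\le e^{C\mu_j}\mathcal M(\delta_j,\mu_j^{-2}).
$$
Iterating and using monotonicity, we get $\mathcal M(3\delta_*/8,\mu^{-2})\le e^{C\mu}$ for all large $\mu$. One more application of (2.8) gives $\mathcal M(\delta_*/4,e^{-\mu\delta_*/8})\le e^{C\mu}$. Hence, for some $N_1$,
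$$
\mathcal M(\delta_*/4,\varrho)\le C\varrho^{-N_1}. \tag{2.16}
$$

Let $V\subset B_1$ be a ball about $x_0$ on which $\phi>-\delta_*/4$. For $u\in\mathcal H_2$ and $x\in V$, define, using the metric $g$,
$$
\widetilde Tu(x)=\int_{\partial B_2}\big(u\,\partial_\nu W(x,\cdot)-W(x,\cdot)\,\partial_\nu u\big)\,dS.
$$
With $G_2$ in place of $W$ this integral equals $u(x)$. So (2.1) gives $L_1\widetilde Tu=Pu$. Both $\widetilde Tu$ and $Tu$ vanish on $V\cap E$, and therefore they agree on $V$.

By Green's formula, $\partial B_2$ may be replaced by a sphere of any small radius $\varrho$ about $x$. Then (2.16) gives
$$
|Tu(x)|\le C\varrho^{-N_1}\sup_{d(x,y)\le\varrho}(|u|+|du|).
$$
Letting $\varrho\to0$, we see that $Tu(x)=0$ whenever $u$ vanishes to sufficiently high order at $x$. ∎

### 2.6. Runge type approximation of jets

**Lemma 2.7.** *Let $x\in X\setminus\overline O$. The $N$-jets at $x$ of elements of $\mathcal H_2$ are exactly the $N$-jets of functions $u$ for which the $(N-2)$-jet of $L_2u$ vanishes at $x$.*

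*Proof.* Let $\ell$ be a distribution of order at most $N$, supported at $x$, which annihilates $\mathcal H_2$. Then $G_2\ell=0$ on $O$. By unique continuation in the connected set $X\setminus\{x\}$, the distribution $G_2\ell$ is supported at $x$. Since $L_2G_2\ell=\ell$, comparison of the highest order terms shows that $G_2\ell$ has order at most $N-2$. So $\ell$ annihilates all the jets in question, and finite dimensional duality completes the proof. ∎

Consequently these jets are freely parametrized by the trace-free symmetric parts of $\nabla^ku(x)$, $k\le N$. A linear map $T$ on $\mathcal H_2$ for which $Tu(x)$ depends only on the $N$-jet at $x$ has the form
$$
Tu=\sum_{k\le N}t_k\cdot\nabla^ku, \tag{2.17}
$$
with trace-free symmetric tensor fields $t_k$. Locally, the components of $t_k$ are combinations, with smooth coefficients, of finitely many functions $Tu$.

A trace-free symmetric tensor field $t$ is *conformal Killing* if the trace-free symmetric part of $\nabla t$ vanishes. Equivalently, $(\nabla t)(\zeta,\dots,\zeta)=0$ for all complex $\zeta$ with $\zeta\cdot\zeta=0$. This system has injective symbol, so its distributional solutions are smooth. We use the following theorem of Dairbekov and Sharafutdinov [DS].

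**(CK)** *On a connected Riemannian manifold of dimension $n\ge2$, a trace-free conformal Killing tensor field which vanishes on a hypersurface, in particular on a nonempty open set, vanishes identically.*

**Lemma 2.8.** *Let $T$ have the form (2.17) on $V$. Suppose that each $Tu$ is locally Lipschitz on $V$, belongs to $H^2_{\rm loc}(V\setminus\partial M)$, and vanishes on $V\cap E$. Suppose also that $L_1Tu=Pu$ almost everywhere in $V\setminus\partial M$, where $P$ has order at most $l$. Then $t_k=0$ for all $k\ge l$.*

*Proof.* Let $N\ge l$. At each point, the expanded expression for $L_1Tu-Pu$ depends on a jet of $u$ of fixed finite order. So at almost every $x$ it vanishes for all $u\in\mathcal H_2$ simultaneously.

By Lemma 2.7, choose $u$ with zero $N$-jet at $x$ and with $\nabla^{N+1}u(x)=h$, an arbitrary trace-free symmetric tensor. Then $Pu$ and $\Delta\nabla^{N-1}u$ vanish at $x$. So does $\Delta\nabla^Nu$, which equals $-\nabla^N(q_2u)$ at $x$. What remains is $2\nabla t_N(x)\cdot h=0$.

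Since $t_N$ is Lipschitz, it satisfies the conformal Killing equation on $V$ in the sense of distributions. It vanishes on $V\cap E$, so $t_N=0$ by (CK). Repeat with $N-1$ in place of $N$. ∎

### 2.7. From local to global results

Let $f$ be as in Theorem 1.5, extended by zero to $\widetilde M$. Let $E$ be the component of $X\setminus\operatorname{supp}f$ containing $E_0$, and let $P$ be multiplication by $f$. By (1.2) and the symmetry of $G_1$, we have $G_1Pu=0$ on $O$ for all $u\in\mathcal H_2$.

If $E\ne X$, there is an accessible point $x_0$, and it belongs to $\operatorname{supp}f$. Proposition 2.1 and Lemma 2.8 with $l=0$ give $Tu=0$ on $V$. Hence $fu=L_1Tu=0$ on $V$ for every $u\in\mathcal H_2$. These functions have no common zero in $V$, by Lemma 2.7. So $f=0$ near $x_0$, which is a contradiction. Thus $E=X$, and Theorem 1.5 is proved. ∎

## 3. Proof of Theorem 1.1

### 3.1. The first linearization

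Let $c_j=\gamma_j(\cdot,\lambda,0)^{1/2}$ be the principal square root, and let $q_j=-\Delta c_j/c_j$. Then $\operatorname{div}(c_j^2\nabla u)=c_jL_j(c_ju)$, and $0$ is not a Dirichlet eigenvalue of $L_j$. The derivative of $\Lambda^\Gamma_{\gamma_j}$ at $f=0$ is
$$
f\mapsto\big(c_j\Lambda_{q_j}(c_jf)-c_j(\partial_\nu c_j)f\big)\big|_\Gamma,
$$
where $\Lambda_{q_j}$ is the Dirichlet-to-Neumann map of $L_j$.

Each $\Lambda_{q_j}$ is a classical pseudodifferential operator with principal symbol $|\xi'|$, and $\Lambda_{q_1}-\Lambda_{q_2}$ has order $-1$; see [LU] for the symbol construction. Comparing terms of order one gives $c_1=c_2$ on $\Gamma$. Terms of order zero then give $\partial_\nu c_1=\partial_\nu c_2$ on $\Gamma$.

Hence $\Lambda_{q_1}f=\Lambda_{q_2}f$ on $\Gamma$ for all $f\in C_0^\infty(\Gamma)$. Green's formula yields (1.2) for $q_1-q_2$, so $q_1=q_2$ by Theorem 1.5. Now $c_1-c_2$ solves $L_1u=0$ with zero Cauchy data on $\Gamma$, and therefore $c_1=c_2$.

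Write $c=c_1$ and $\gamma_0=c^2$, and extend these functions to $\widetilde M$. Put $L=\operatorname{div}(\gamma_0\nabla\,\cdot)$ and $\mathcal H=c^{-1}\mathcal H_2$. After conjugation by $c$, the results of Section 2 apply to $L$ and $\mathcal H$.

### 3.2. Higher order linearizations

Let $m\ge2$, and assume inductively that the Taylor polynomials of $\gamma_1$ and $\gamma_2$ at $(\lambda,0)$ agree up to degree $m-2$. Let $Q(x,s,p)$ be the homogeneous part of degree $m-1$ of $(\gamma_1-\gamma_2)(x,\lambda+s,p)$. Its coefficients are in $C^{1,\alpha}(M)$. We must prove that $Q=0$.

Let $u\in\mathcal H$, real valued if $\mathbb K=\mathbb R$. Let $u_j^\varepsilon=\lambda+\varepsilon u+O(\varepsilon^2)$ solve (1.1) for $\gamma_j$, with $f=\varepsilon u|_{\partial M}$. The difference of the two fluxes $\gamma_j\nabla u_j^\varepsilon$ is
$$
\gamma_0\nabla(u_1^\varepsilon-u_2^\varepsilon)+\varepsilon^mQ(x,u,du)\nabla u+O\big(|\varepsilon|\,\|u_1^\varepsilon-u_2^\varepsilon\|_{C^{2,\alpha}}+|\varepsilon|^{m+1}\big)
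$$
in $C^{1,\alpha}$. Schauder estimates give $u_1^\varepsilon-u_2^\varepsilon=\varepsilon^mw+O(\varepsilon^{m+1})$, where $w=w[u]\in C^{2,\alpha}(M)$ satisfies
$$
Lw=-\operatorname{div}(Q(x,u,du)\nabla u),\qquad w|_{\partial M}=0,\qquad(\gamma_0\partial_\nu w+Q\,\partial_\nu u)|_\Gamma=0. \tag{3.1}
$$
These identities are polynomial in $u$, so they hold for complex $u\in\mathcal H$ as well. Let $w(u_1,\dots,u_m)$ be the symmetric multilinear form associated with $w[u]$. Extend $w$ and $Q$ by zero to $\widetilde M$.

**Lemma 3.1.** *Suppose that $Q=0$ on $E$, and that either $E=E_0$ or $Q=0$ on $\Gamma_0$. Then $Q=0$ near every accessible point.*

*Proof.* **Step 1: $w$ depends only on first order jets.** Fix $u_1,\dots,u_{m-1}\in\mathcal H$, and put $Tu=w(u_1,\dots,u_{m-1},u)$. By the polarized form of (3.1), the normal derivative of $Tu$ on $\Gamma$ is a first order operator applied to $u$, with $C^{1,\alpha}$ coefficients.

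Choose a first order operator $T_0$ on $M$ whose coefficients are in $C^{2,\alpha}$, vanish on $\partial M$, and have those coefficients as their normal derivatives on $\Gamma_0$. If $Q=0$ on $\Gamma_0$, take $T_0=0$.

Then $(T-T_0)u$ vanishes on $\partial M$ and has zero Cauchy data on $\Gamma_0$. Its extension by zero is in $H_0^1(\widetilde M)$ and vanishes on $E_0$. It solves $L(T-T_0)u=Pu$ in $X$, where $P$ is a differential operator with bounded coefficients that vanish on $E$.

By Proposition 2.1, $Tu(x)$ depends only on a finite jet of $u$ for $x\in V$. The neighborhood $V$ is independent of $u_1,\dots,u_{m-1}$. Moreover $Tu$ is Lipschitz and vanishes on $E$, and off $\partial M$ the expression $LTu$ has order two in $u$. Lemma 2.8 with $l=2$ shows that $Tu(x)$ depends only on $u(x)$ and $du(x)$.

By symmetry the same holds in each of the $m$ arguments. Therefore, on $V$,
$$
w[u]=\sigma(x,u,du),\qquad\sigma(x,s,p)=\sum_{j=0}^ms^{m-j}\sigma_j(x)(p,\dots,p).
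$$
The symmetric tensor fields $\sigma_j$ are locally Lipschitz on $V$, are $C^2$ on $V\cap M^{\rm int}$, and vanish on $V\cap E$.

**Step 2: $\sigma$ is independent of $p$.** Work in an orthonormal frame at $x\in V\cap M^{\rm int}$, and let $b=\gamma_0^{-1}d\gamma_0$. By Lemma 2.7, we may prescribe freely $s=u(x)$, $p=du(x)$, and the trace-free part $H$ of the Hessian. The full Hessian is
$$
u_{ik}=H_{ik}-\tfrac1n(b\cdot p)\delta_{ik}.
$$
Upper indices will denote $p$-derivatives, and $\nabla_k$ acts on the coefficients of $\sigma$. Modulo terms depending only on $(x,s,p)$, we have
$$
\begin{aligned}
\gamma_0^{-1}Lw&\equiv\sigma^{ik}u_{il}u_{kl}+2(\nabla_k\sigma^i+p_k\partial_s\sigma^i)u_{ik},\\
\operatorname{div}(Q\nabla u)&\equiv Q^ip_ku_{ik}.
\end{aligned}
$$
In the first formula, the third order term $\sigma^i\Delta u_i\equiv-\sigma^ib_ku_{ik}$ has cancelled against $b\cdot dw$. The parts of (3.1) that are quadratic and linear in $H$ give
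$$
\sigma^{ik}H_{il}H_{kl}=0, \tag{3.2}
$$
$$
\Big(2\nabla_k\sigma^i-\tfrac2n(b\cdot p)\sigma^{ik}+2p_k\partial_s\sigma^i+\gamma_0^{-1}Q^ip_k\Big)H_{ik}=0. \tag{3.3}
$$

Take $H$ diagonal, with nonzero entries $1$ and $-1$. Then (3.2) gives $\sigma^{ii}+\sigma^{kk}=0$ for all $i\ne k$, without summation. So $\sigma$ is harmonic in $p$, and each $\sigma_j$ is trace-free.

Next take $p=\zeta$ and $H=\zeta\otimes\zeta$ in (3.3), where $\zeta\cdot\zeta=0$. The last two terms drop out. For $j\ge1$, the coefficient of $s^{m-j}$ gives
$$
(\nabla\sigma_j)(\zeta,\dots,\zeta)=\tfrac{j-1}n(b\cdot\zeta)\,\sigma_j(\zeta,\dots,\zeta).
$$
Thus $\gamma_0^{-(j-1)/n}\sigma_j$ is conformal Killing on $V\cap M^{\rm int}$. It is Lipschitz and vanishes off $M$, so it is conformal Killing on all of $V$. By (CK), $\sigma_j=0$ for $j\ge1$.

**Step 3: $Q$ vanishes.** Now (3.3) reads $Q^iH_{ik}p_k=0$. For real $p\neq0$, the vector $Hp$ is arbitrary as $H$ ranges over the trace-free symmetric matrices. Hence $Q$ is independent of $p$.

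Write $Q=\gamma_0\beta(x)s^{m-1}$ and $w=\sigma_0(x)u^m$. Equation (3.1) becomes
$$
s^m\gamma_0^{-1}L\sigma_0+s^{m-1}(2m\,d\sigma_0+d\beta)\cdot p+(m-1)s^{m-2}(m\sigma_0+\beta)\,p\cdot p=0.
$$
So $\beta=-m\sigma_0$, and then $d\sigma_0=0$. The Lipschitz function $\sigma_0$ is therefore constant on $V$. It vanishes on $V\cap E$, so $\sigma_0=0$ and $Q=0$ on $V$. ∎

Apply Lemma 3.1 first with $E=E_0$. Every point of $\Gamma_0$ is then accessible, so $Q=0$ on $\Gamma_0$.

Next let $E$ be the component containing $E_0$ of the interior of $\{x\in X:Q(x,\cdot,\cdot)=0\}$. If $E\ne X$, Lemma 3.1 enlarges $E$ at an accessible point, which is impossible. Hence $Q=0$ on $M$. This completes the induction and the proof of Theorem 1.1. ∎

## Appendix A. Well-posedness of the Dirichlet problem

The argument is the standard one, as in [KKU, Appendix B]. By (i) and the chain rule, the map $u\mapsto\gamma(\cdot,u,du)$ sends bounded subsets of $C^{2,\alpha}(M)$ to bounded subsets of $C^{1,\alpha}(M)$. The same holds for every $(\tau,p)$-derivative of $\gamma$. Taylor's formula then shows that
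$$
(f,u)\mapsto\big(\operatorname{div}(\gamma(x,u,du)\nabla u),\ u|_{\partial M}-\lambda-f\big)\in C^\alpha(M)\times C^{2,\alpha}(\partial M)
$$
is smooth.

This map vanishes at $(0,\lambda)$. Its $u$-derivative there is
$$
v\mapsto\big(\operatorname{div}(\gamma(\cdot,\lambda,0)\nabla v),\ v|_{\partial M}\big).
$$
By (ii) and integration by parts the derivative is injective, and by Schauder theory it is Fredholm of index zero. The implicit function theorem gives, for small $f$, a unique solution near $\lambda$, depending smoothly on $f$.
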